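\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setenumerate{label={\rm(\alph*)}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbb M}
\newcommand{\eps}{\varepsilon}
\newcommand{\dO}{\partial\Omega}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Half a derivative of $u_t$ up to the boundary]{Half a derivative of $u_t$ for degenerate parabolic systems, up to the boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider parabolic systems with power or Orlicz growth, among them the (symmetric) $p$-Laplace system and the Stokes system for power-law fluids with the no-slip condition. We show that $u_t$ belongs to $W^{1/2,2}$ in time and space, up to the boundary, for all $1<p<\infty$. Frehse and Schwarzacher had obtained Nikolskij estimates of order $\frac12$ in time and, without boundary, of order $\frac14$ in space. They conjectured that $\frac14$ is the best order as $p\to\infty$. We show that $\frac12$ is optimal in this class of systems, in time for each $p$ and in space as $p\to\infty$. The proof also yields the natural estimate $V(\eps u)\in W^{1,2}$ up to the boundary for the steady and the unsteady $p$-Stokes system.
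\end{abstract}
\maketitle

\section{Introduction}

This paper is about the fractional differentiability of the time derivative of solutions to degenerate or singular parabolic systems. We prove that $u_t$ has half a derivative in $L^2$, in every direction and up to the boundary. The starting point is the work of Frehse and Schwarzacher \cite{FS}. We first describe the results for the model case.

\subsection{The parabolic $p$-Laplace system}
Let $\Omega\subset\R^n$ and $Q_T=(0,T)\times\Omega$. Let $D$ stand for the gradient $\nabla$ or for the symmetric gradient $\eps$. Consider
\begin{equation}\label{plap}
u_t-\Div(|Du|^{p-2}Du)=f\ \text{ in }Q_T,\qquad u=0\ \text{ on }(0,T)\times\dO,\qquad u(0)=u_0 .
\end{equation}
For $0<\alpha<1$, a function $g\in L^2$ lies in the Nikolskij space $\cN^{\alpha,2}$ if $h^{-\alpha}\|g(\cdot+h)-g\|_2$ is bounded. It lies in the smaller Sobolev space $W^{\alpha,2}$ if this quantity is square integrable with respect to $dh/h$. For instance, $\cN^{1/2,2}$ allows jumps and $W^{1/2,2}$ does not.

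By \cite[Theorem 2.3]{FS}, if $f,f_t\in L^2$, then $u_t\in\cN^{1/2,2}$ in time. If $\Omega=\R^n$ and the data are also regular in space, then $u_t\in\cN^{1/4,2}$ in space \cite[Theorem 2.4]{FS}. For the full gradient the spatial order rises up to $\frac12$ in a range of exponents around $2$. For periodic solutions and $p\ge2$ it is $\min\{\frac12,\frac14+\frac1p\}$ \cite[Theorem 2.6]{FS}. It is conjectured in \cite[Remark 5.5]{FS} that $\frac14$ is the best order as $p\to\infty$. Spatial estimates on bounded domains are left open there.

We prove the following, for positive times.
\begin{itemize}
\item Half a time derivative of $f$ gives $u_t\in W^{1/2,2}$ in time (Theorem \ref{thm:time}).
\item For data that are regular in space, $u_t\in W^{1/2,2}$ in space as well. This holds for all $p$, on $\R^n$ and on bounded smooth domains (Theorem \ref{thm:space}). So the conjecture is false.
\item For $p>2$ and without any spatial regularity of the data or the domain, $u_t$ still has the spatial order $\frac p{3p-4}$, and this order is exact (Theorems \ref{thm:rough} and \ref{thm:opt}).
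\end{itemize}

Later work on $u_t$ has taken other directions. Local estimates for the non-degenerate symmetric $p$-Laplacian are in \cite{BK}, and estimates for square integrable data are in \cite{CM}. For the scalar equation with $f=0$ and $p>2$, the time derivative is locally bounded \cite{LLYZ} and locally H\"older continuous with a small exponent \cite{KY}. These pointwise results use scalar techniques and do not give the estimates above. Nikolskij estimates of order $\frac12$ in time were known earlier for evolution variational inequalities \cite{Sav}.

\subsection{General systems}
As in \cite{FS}, all that we need is a convex integrand $F(x,Q)$ whose Hessian is comparable to that of an Orlicz function $\phi(|Q|)$. With $A=D_QF$ the system reads
\begin{equation}\label{sys}
u_t-\Div A(x,Du)=f\ \text{ in }Q_T,\qquad u=0\ \text{ on }(0,T)\times\dO,\qquad u(0)=u_0 .
\end{equation}
In this class the order $\frac12$ in time cannot be raised for any $p$, even if $f=0$.

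\subsection{Non-Newtonian fluids}
Slow flows of power-law or Carreau fluids are described by
\begin{equation}\label{stokes}
u_t-\Div A(x,\eps u)+\nabla\pi=f,\qquad \Div u=0\quad\text{ in }Q_T,
\end{equation}
with $n\ge2$ and the same initial and boundary conditions.

To reach the boundary we need $\nabla V(\eps u)\in L^2$, where $V(Q)=|Q|^{(p-2)/2}Q$ in the model case. Without the pressure, this estimate is due to Berselli and R\r u\v zi\v cka \cite{BR22} and, for all $p$ including the degenerate steady case, to Behn and Diening \cite{BD}. With the pressure and the no-slip condition, it is known for quadratic growth \cite{FuS} and for certain planar problems. In general only estimates with a loss in the normal direction were available, see \cite{MNR,BKR,BR17} and the discussion in \cite{BD}. Theorem \ref{thm:second} removes this loss in all dimensions and for all $p$.

\smallskip
One idea underlies Theorems \ref{thm:time}--\ref{thm:second}. Both the half derivative and the pressure lead to nonlocal bilinear expressions in $A(x,Du)$ and $Du$. Weighted norm inequalities do not apply to them, because the natural weight $|Du|^{p-2}$ may vanish on open sets. We therefore split both factors according to the dyadic size of $|Du|$. On comparable levels the weight is constant. Distant levels have disjoint supports, and their interaction is controlled, with geometric decay, by the Dirichlet energy that $V(Du)$ spends in passing from one level to the other.

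Several ingredients are borrowed. Dyadic truncation goes back to Maz'ya \cite{Maz}. The gain of half a time derivative by a nonlocal test function is familiar for linear equations \cite{Kap,ABES}. Lemma \ref{lem:besov} uses a reproducing formula supported in a cone, as in \cite{Ryc}. The function $h$ in Lemma \ref{lem:form} is the Stokes pressure of \cite{LLP}. We approximate by integrands of quadratic growth, as is done in \cite{MNR,BD}.

\section{Assumptions and main results}

Let $\M=\R^{N\times n}$ if $D=\nabla$, and let $\M$ be the space of symmetric $n\times n$ matrices if $D=\eps$.

\begin{assumption}\label{ass1}
There is $\kappa\ge1$ such that the following holds.
\begin{enumerate}
\item $\phi\in C^1([0,\infty))\cap C^2((0,\infty))$ and $\phi(0)=\phi'(0)=0$. The function $a(s):=\phi'(s)/s$ is positive and $\kappa^{-1}a\le\phi''\le\kappa a$.
\item $F$ is measurable in $x$, $F(x,\cdot)\in C^1(\M)\cap C^2(\M\setminus\{0\})$, $F(x,0)=0$ and $A(x,0)=0$. For $P,Q\in\M$ with $Q\neq0$,
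\[
\kappa^{-1}a(|Q|)|P|^2\le D_QA(x,Q)P:P\le\kappa\,a(|Q|)|P|^2 .
\]
\end{enumerate}
\end{assumption}

\begin{assumption}\label{ass2}
$|A(x,Q)-A(y,Q)|\le\kappa\,\phi'(|Q|)\,|x-y|$ for all $x,y,Q$.
\end{assumption}

We put $V(Q)=\sqrt{a(|Q|)}\,Q$ and write $\phi^*$ for the conjugate of $\phi$. We speak of \emph{$p$-growth} if $a(s)=(\mu^2+s^2)^{(p-2)/2}$ with $\mu\ge0$. These are the structure conditions of \cite{FS}, with the shift $\mu$ absorbed in $\phi$.

Test functions are the elements of $C_c^\infty(\Omega)$, required to be solenoidal in the case of \eqref{stokes}. Let $H$ be their closure in $L^2(\Omega)$, and $W$ their closure in the norm $\|v\|_2+\|\nabla v\|_{L^\phi}$. Let $\Pi$ be the orthogonal projection of $L^2(\Omega)$ onto $H$. Both systems are gradient flows in $H$ of the convex functional $J(v)=\int_\Omega F(x,Dv)\,dx$ with domain $W$. By \cite[Theorem 3.6]{Bre}, for $u_0\in H$ and $f\in L^2(Q_T)$ there is a unique solution $u\in C([0,T];H)$. It satisfies $\sqrt t\,u_t\in L^2(0,T;H)$ and
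\begin{equation}\label{weak}
\int_\Omega u_t\cdot\xi+A(x,Du):D\xi\,dx=\int_\Omega f\cdot\xi\,dx\qquad\text{for all }\xi\in W\text{ and a.e. }t .
\end{equation}
From now on $u$ denotes this solution of \eqref{sys} or \eqref{stokes}, and $0<\tau<T$.

\begin{theorem}\label{thm:time}
Let $\Omega$ be any open set and let Assumption \ref{ass1} hold. If $u_0\in H$ and $f\in W^{1/2,2}(0,T;L^2(\Omega))$, then
\[
\|u_t\|^2_{W^{1/2,2}(\tau,T;L^2(\Omega))}+\int_\tau^T\!\!\int_\Omega|\partial_tV(Du)|^2
\le C\big(\|u_0\|_2^2+\|f\|^2_{W^{1/2,2}(0,T;L^2(\Omega))}\big),
\]
where $C=C(n,N,\kappa,\tau,T)$.
\end{theorem}

For the space direction we measure the data by
\[
K:=\int_\Omega|u_0|^2+|\nabla u_0|^2+\phi(|Du_0|)\,dx+\int_{Q_T}|f|^2+\phi^*(|f|)+\phi^*(|\nabla f|)\,dx\,dt .
\]
The term $\phi^*(|f|)$ is omitted if $\Omega=\R^n$.

\begin{theorem}\label{thm:space}
Let $\Omega$ be $\R^n$ or a bounded domain of class $C^\infty$, and let Assumptions \ref{ass1} and \ref{ass2} hold. If $u_0\in W$, $K<\infty$ and $f_t\in L^2(Q_T)$, then
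\[
\|u_t\|^2_{W^{1/2,2}((\tau,T)\times\Omega)}\le C\big(K+\|f_t\|^2_{L^2(Q_T)}\big),
\]
where $C=C(\Omega,N,\kappa,\tau,T)$.
\end{theorem}

In particular $u_t\in L^{2(n+1)/n}((\tau,T)\times\Omega)$. The periodic case is treated exactly like $\R^n$. If $\Omega$ is bounded and $\phi$ grows at least quadratically, then any $u_0\in H$ is admissible, since one may restart at a positive time. On $\R^n$ the condition $\nabla u_0\in L^2$ cannot be dropped, see Remark \ref{rem:u0}.

The proof of Theorem \ref{thm:space} depends on the next result. On $\R^n$ it is standard, compare \cite[Proposition 5.1]{FS}.

\begin{theorem}\label{thm:second}
Let $\Omega$ and $F$ be as in Theorem \ref{thm:space}. If $u_0\in W$ and $K<\infty$, then
\[
\sup_{0<t<T}\|\nabla u(t)\|_2^2+\int_{Q_T}|\nabla V(Du)|^2\le C(\Omega,N,\kappa,T)\,K .
\]
If $\Omega$ is bounded and $f\in W^{1,\phi^*}(\Omega)$, then the weak solution $v\in W^{1,\phi}_0(\Omega)$ of the steady version of \eqref{sys} or \eqref{stokes} satisfies
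\[
\|V(Dv)\|^2_{W^{1,2}(\Omega)}\le C(\Omega,N,\kappa)\int_\Omega\phi^*(|f|)+\phi^*(|\nabla f|)\,dx .
\]
\end{theorem}

For $p$-growth, the hypotheses of Theorem \ref{thm:time} alone already give spatial regularity. We extend $u$ by zero outside $\Omega$.

\begin{theorem}\label{thm:rough}
In Theorem \ref{thm:time}, let $\Omega$ be bounded and let $F$ have $p$-growth with $p\ge2$. Then, with $\beta_p:=\frac p{3p-4}$,
\begin{equation}\label{rough}
\sup_{0<|y|\le1}|y|^{-2\beta_p}\int_\tau^T\!\!\int_{\R^n}|u_t(t,x+y)-u_t(t,x)|^2\,dx\,dt<\infty .
\end{equation}
\end{theorem}

Note that $\beta_p>\frac13$ for all $p$, and $\beta_p>\frac12$ for $p<4$. The last theorem shows in which sense the exponents are optimal.

\begin{theorem}\label{thm:opt}
\begin{enumerate}
\item Let $1<p<\infty$ and $n=N=1$. There are $\Omega$, $T$, $\tau$, $u_0$ and an integrand with $p$-growth, satisfying all hypotheses of Theorem \ref{thm:space} with $f=0$, such that $u_t\notin\cN^{\alpha,2}(\tau,T;L^2(\Omega))$ for every $\alpha>\frac12$.
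\item Let $p>4$. The scalar equation \eqref{plap} with $f=0$ has a solution as in Theorem \ref{thm:space} such that $u_t\notin L^2(\tau,T;\cN^{\alpha,2}(\Omega))$ for every $\alpha>\frac12+\frac1{p-2}$.
\item Let $p>2$. The exponent $\beta_p$ in Theorem \ref{thm:rough} cannot be increased, even for \eqref{plap} on an interval with $u_0=0$.
\end{enumerate}
\end{theorem}

We do not determine the best spatial order for a fixed $p$ and smooth data. Nor do we determine the best order in time for the particular integrand $\frac1p|Q|^p$.

\section{Preliminaries}

\subsection{Notation and standard facts}
We write $\lesssim$ and $\sim$ for estimates whose constants have the dependence stated in the theorem at hand. The norm of $L^2$ is $\|\cdot\|_2$, and $(\nabla v)_{ij}=\partial_jv_i$. For $\psi\in C_c^\infty(\R^d)$ and an open set $U\subset\R^d$ we put $\psi_r=r^{-d}\psi(\cdot/r)$ and $U_r=\{z:\overline{B_r(z)}\subset U\}$. By Plancherel's theorem,
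\begin{equation}\label{planch}
\int_0^\infty\|\psi_r*g\|_2^2\,\frac{dr}r\lesssim\|g\|_2^2\qquad\text{if }\int\psi=0 .
\end{equation}

Assumption \ref{ass1} gives
\begin{equation}\label{index}
\lambda^\kappa\phi'(s)\le\phi'(\lambda s)\le\lambda^{1/\kappa}\phi'(s)\qquad(0<\lambda\le1).
\end{equation}
It also gives, see \cite{DE},
\begin{gather}
|A(x,Q)|\sim\phi'(|Q|),\qquad F(x,Q)\sim\phi(|Q|)\sim|V(Q)|^2\sim\phi^*(|A(x,Q)|),\notag\\
(A(x,Q)-A(x,P)):(Q-P)\sim|V(Q)-V(P)|^2\sim a(|P|+|Q|)|Q-P|^2 .\label{mono}
\end{gather}
The map $V$ is a $C^1$-diffeomorphism of $\M\setminus\{0\}$, and its derivative at $Q$ changes lengths by a factor $\sim a(|Q|)^{1/2}$.

For $v$ with zero boundary values we use Korn's inequality $\int\phi(|\nabla v|)\lesssim\int\phi(|Dv|)$ and, on bounded domains, Poincar\'e's inequality $\int\phi(|v|)\lesssim\int\phi(|\nabla v|)$. Their constants depend on $\phi$ only through $\kappa$, see \cite{DRS}. We also use the identity
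\begin{equation}\label{second}
\partial_j\partial_kv_i=\partial_j(\eps v)_{ik}+\partial_k(\eps v)_{ij}-\partial_i(\eps v)_{jk}.
\end{equation}

The basic estimates for the gradient flow are \cite[Theorem 3.6]{Bre}
\begin{align}
\sup_t\,tJ(u(t))+\int_0^Tt\|u_t\|_2^2\,dt&\lesssim\|u_0\|_2^2+\|f\|_{L^2(Q_T)}^2,\label{en1}\\
\sup_tJ(u(t))+\int_0^T\|u_t\|_2^2\,dt&\lesssim J(u_0)+\|f\|_{L^2(Q_T)}^2 .\label{en2}
\end{align}
By \eqref{mono}, two solutions with the same initial value satisfy
\begin{equation}\label{stab}
\sup_t\|u-\tilde u\|_2^2+\int_{Q_T}|V(Du)-V(D\tilde u)|^2\lesssim\|f-\tilde f\|^2_{L^2(Q_T)} .
\end{equation}

\subsection{Preliminary estimates}\label{ssec:pre}
The estimates of this subsection do not involve the equation. Let $U\subset\R^d$ be open, and let Assumptions \ref{ass1} and \ref{ass2} hold with $U$ in place of $\Omega$. Let $q:U\to\M$ satisfy $V(q)\in W^{1,2}(U)$, and put
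\[
\sigma=A(\cdot,q),\qquad G=|V(q)|+|\nabla V(q)| .
\]
Fix $0\le\zeta\in C_c^\infty((\frac12,2))$ with $\sum_{j\in\mathbb Z}\zeta(2^{-j}s)=1$ for $s>0$. Fix also a smooth $\chi$ with $\chi=0$ on $[0,\frac14]$ and $\chi=1$ on $[\frac12,\infty)$. Define
\begin{gather*}
q_j=\zeta(2^{-j}|q|)\,q,\qquad\sigma_j=\zeta(2^{-j}|q|)\,\sigma,\qquad\chi_j=\chi(2^{-j}|q|),\\
a_j=a(2^j),\qquad E_j=\{2^{j-2}\le|q|\le2^{j+1}\},\qquad g_j=\|G\|_{L^2(E_j)} .
\end{gather*}
Then $q=\sum q_j$, $\sigma=\sum\sigma_j$ and $\sum g_j^2\le4\|G\|_2^2$.

\begin{lemma}\label{lem:dyadic}
\begin{enumerate}
\item We have $\phi(2^j)\|\nabla\chi_j\|_2^2\lesssim g_j^2$ and
\[
|q_j|+|\nabla q_j|\lesssim a_j^{-1/2}G\,1_{E_j},\qquad|\sigma_j|+|\nabla\sigma_j|\lesssim a_j^{1/2}G\,1_{E_j}.
\]
\item Let $|j-k|\ge3$ and $l=\max\{j,k\}$. Then
\[
|\sigma_j(y)|\,|q_k(z)|\lesssim2^{-|j-k|/\kappa}\phi(2^l),
\]
and the left-hand side vanishes unless $\{\chi_l(y),\chi_l(z)\}=\{0,1\}$.
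\end{enumerate}
\end{lemma}

\begin{proof}
The functions $q_j,\sigma_j,\chi_j$ are Lipschitz functions of $V(q)$ and of the point in $U$. On $E_j$ we have $a(|q|)\sim a_j$ and $|V(q)|^2\sim\phi(2^j)\sim4^ja_j$. So (a) follows from the chain rule and Assumption \ref{ass2}.

The product in (b) is $\lesssim\phi'(2^j)2^k$, and \eqref{index} gives the stated bound. On the level $l$ we have $|q|>2^{l-1}$, so $\chi_l=1$. On the other level $|q|<2^{l-2}$, so $\chi_l=0$.
\end{proof}

The next lemma produces the half derivative.

\begin{lemma}\label{lem:square}
Let $\psi,\theta\in C_c^\infty(B_1)$ have vanishing moments of order $0$ and $1$. Then
\[
\int_0^\infty\!\!\int_{U_r}|\psi_r*q|\,|\theta_r*\sigma|\,dz\,\frac{dr}{r^3}\le C\|G\|_{L^2(U)}^2,
\]
where $C$ does not depend on $U$.
\end{lemma}

\begin{proof}
Let $S_{jk}$ be the same integral with $q_k$ and $\sigma_j$ in place of $q$ and $\sigma$. It suffices to bound $\sum_{j,k}S_{jk}$.

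Write $\psi=\Div\Psi$ with $\Psi\in C_c^\infty(B_1;\R^d)$. Then $\int\Psi=0$, and $\psi_r*q_k=r\Psi_r*(1_U\nabla q_k)$ on $U_r$. The same applies to $\theta$. The Cauchy--Schwarz inequality, \eqref{planch} and Lemma \ref{lem:dyadic}(a) give
\[
S_{jk}\lesssim\|\nabla\sigma_j\|_2\|\nabla q_k\|_2\lesssim g_jg_k\qquad\text{for }|j-k|\le2 .
\]

Now let $|j-k|\ge3$ and $l=\max\{j,k\}$. If $y,y'\in B_r(z)\subset U$, then $r\ge|y-y'|/2$ and the segment $[y,y']$ lies in $U$. Integrating first in $z$ and $r$, and using Lemma \ref{lem:dyadic}(b), we get
\begin{align*}
S_{jk}&\lesssim\iint_{[y,y']\subset U}\frac{|\sigma_j(y)||q_k(y')|}{|y-y'|^{d+2}}\,dy\,dy'\\
&\lesssim2^{-|j-k|/\kappa}\phi(2^l)\iint_{[y,y']\subset U}\frac{1_{\{\chi_l(y)=1,\ \chi_l(y')=0\}}}{|y-y'|^{d+2}}\,dy\,dy' .
\end{align*}
We claim that the last integral is $\lesssim\|\nabla\chi_l\|_2^2$. By polar coordinates for $y'-y$ and Fubini's theorem, it is enough to prove
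\[
\int_{\{b=1\}}\int_{\{b=0\}}\frac{ds\,dt}{|t-s|^3}\lesssim\int_I|b'|^2
\]
for an absolutely continuous function $b$ on an interval $I$. Let $b(t)=1$, and let $\delta$ be the distance from $t$ to $\{b=0\}$. The inner integral is at most $\delta^{-2}$. Moreover $1\le2\delta\,\mathcal M(1_Ib')(t)$, where $\mathcal M$ is the Hardy--Littlewood maximal operator. The boundedness of $\mathcal M$ on $L^2(\R)$ proves the claim.

Hence $S_{jk}\lesssim2^{-|j-k|/\kappa}g_l^2$, and summation over $j$ and $k$ finishes the proof.
\end{proof}

We also need to recover the norm of $W^{1/2,2}(\Omega)$ from interior averages that do not see the pressure. Put $\cC g=\nabla g$ in the case of \eqref{sys}, and $\cC g=\nabla g-(\nabla g)^T$ in the case of \eqref{stokes}.

\begin{lemma}\label{lem:besov}
Let $\Omega$ be $\R^n$ or a bounded smooth domain. There is a finite set of kernels $\theta\in C_c^\infty(B_1)$ such that every $g\in H$ satisfies
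\[
\|g\|^2_{W^{1/2,2}(\Omega)}\lesssim\|g\|_2^2+\sum_\theta\int_0^1\!\!\int_{\Omega_r}|\theta_r*\nabla\cC g|^2\,r^2\,dx\,dr .
\]
\end{lemma}

\begin{proof}
Cover $\overline\Omega$ by finitely many open sets $O$, each with a ball $B=B_c(e)\subset B_1$ and a number $r_0\le1$ such that $x-re\in\Omega_{cr}$ for $x\in O\cap\Omega$ and $0<r\le r_0$. Let $\{\xi_O\}$ be a subordinate smooth partition of unity. If $\Omega=\R^n$, take $O=\R^n$ and $\xi_O=1$.

Fix $O$. Choose $\varrho\in C_c^\infty(B)$ with integral $1$ and vanishing first moments. Then $x_j\varrho=\sum_l\partial_l\theta^{jl}$ for some $\theta^{jl}\in C_c^\infty(B)$. On $O\cap\Omega$ we have $\frac d{dr}\varrho_r*g=-\sum_j(x_j\varrho)_r*\partial_jg$. Integration in $r$ gives
\[
g=\varrho_{r_0}*g+\tilde g+\nabla h,\qquad\tilde g=\int_0^{r_0}\gamma(r)\,\frac{dr}r,\qquad
\gamma_i(r)=r^2\sum_{j,l}\theta^{jl}_r*\partial_l(\cC g)_{ij}.
\]
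Here the term $\nabla h$ is absent for \eqref{sys}, and $h=\int_0^{r_0}\sum_j(x_j\varrho)_r*g_j\,dr$ for \eqref{stokes}.

As kernels $\theta$ we take the functions $\theta^{jl}(e+c\,\cdot)$ and their first derivatives. Denote the right-hand side of the lemma by $S^2$. Then
\[
\int_0^{r_0}\Big(\|\gamma(r)\|^2_{L^2(O\cap\Omega)}+r^2\|\nabla\gamma(r)\|^2_{L^2(O\cap\Omega)}\Big)\frac{dr}{r^2}\lesssim S^2 .
\]
The $J$-method for $W^{1/2,2}=(L^2,W^{1,2})_{1/2,2}$, see \cite[Chapter 3]{BL}, yields $\|\xi_O\tilde g\|_{W^{1/2,2}(\Omega)}\lesssim S$. Also $\|\tilde g\|_{L^2(O\cap\Omega)}\lesssim S$. This settles the case of \eqref{sys}.

For \eqref{stokes}, the definition of $h$ and the decomposition of $g$ give $\|h\|_{W^{1,2}(O\cap\Omega)}\lesssim S$. Since $\Pi\nabla(\xi_Oh)=0$,
\[
g=\Pi g=\Pi\sum_O\big(\xi_O\,\varrho_{r_0}*g+\xi_O\tilde g-h\nabla\xi_O\big).
\]
The projection $\Pi$ is bounded on $L^2$ and on $W^{1,2}$, hence on $W^{1/2,2}$. The lemma follows.
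\end{proof}

\section{Estimates in time direction}

From here on we write $w=u_t$, $q=Du$, $\sigma=A(x,q)$ and $V=V(q)$.

We prepare the proof of Theorem \ref{thm:time}. Replace $f$ by $\Pi f$, extend it to an element of $W^{1/2,2}(\R;H)$ of comparable norm, and continue $u$ to all $t>0$. By mollification, \eqref{stab} and lower semicontinuity, we may assume that $f_t\in L^2(\R;H)$. No constant will depend on this. Put
\[
K_0=\|u_0\|_2^2+\|f\|^2_{W^{1/2,2}(\R;H)},\qquad I_s=(\tau-s,T+s),\qquad\Phi(s)=\int_{I_s}\|\partial_tV\|_2^2\,dt .
\]
By \eqref{en1}, the integral of $\|w\|_2^2+\|V\|_2^2$ over $I_{\tau/2}$ is $\lesssim K_0$. For $g\in L^2(\R;H)$ let $[g]^2=\int_\R|\omega|\,\|\hat g(\omega)\|_2^2\,d\omega$, the square of the seminorm of $W^{1/2,2}(\R;H)$.

\begin{proposition}\label{pro:time}
We have $\Phi(\tau/2)<\infty$. Let $0\le s<s'\le\tau/2$ and $\delta=(s'-s)/3$. Let $\eta\in C_c^\infty(I_{s+\delta})$ satisfy $0\le\eta\le1$, $\eta=1$ on $I_s$ and $|\eta'|\le2/\delta$. Then
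\begin{align}
\Phi(s)&\lesssim[\eta f]\,[\eta w]+\delta^{-1}K_0,\label{t1}\\
[\eta w]^2&\lesssim\Phi(s')+\delta^{-1}K_0 .\label{t2}
\end{align}
\end{proposition}

\begin{proof}
Subtract \eqref{weak} at the times $t+h$ and $t$, and test with $h^{-2}\eta^2(u(t+h)-u(t))$. Integrate in $t$, use \eqref{mono} and let $h\to0$. This gives
\[
c\int\eta^2\|\partial_tV\|_2^2\,dt\le\int\eta|\eta'|\,\|w\|_2^2\,dt+\iint\eta^2f_t\cdot w\,dx\,dt .
\]
The same holds for every cut-off function in $C_c^\infty((0,\infty))$, so $\Phi(\tau/2)<\infty$. Since $\eta^2f_t\cdot w=(\eta f)_t\cdot\eta w-\eta\eta'f\cdot w$, Plancherel's theorem gives \eqref{t1}.

For \eqref{t2}, fix $0\ne\psi\in C_c^\infty((-1,1))$ with vanishing moments of order $0$ and $1$. With convolution in time,
\[
[g]^2=c_\psi\int_0^\infty\|\psi_r*g\|^2_{L^2(\R;H)}\,\frac{dr}{r^2}.
\]
Take $g=\eta w$. The range $r\ge\delta$ contributes $\lesssim\delta^{-1}K_0$. For $r<\delta$, the norm of $\psi_r*(\eta w)-\eta\,\psi_r*w$ is $\lesssim r\delta^{-1}K_0^{1/2}$. Hence
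\[
[\eta w]^2\lesssim\int_0^\delta\!\!\int_{I_{s+\delta}}\|\psi_r*w\|_2^2\,dt\,\frac{dr}{r^2}+\delta^{-1}K_0 .
\]
Convolve \eqref{weak} with $\psi_r$ and test with $\psi_r*w=r^{-1}(\psi')_r*u\in W$. Young's inequality gives
\[
\|\psi_r*w\|_2^2\le\|\psi_r*f\|_2^2+\frac2r\int_\Omega|(\psi')_r*q|\,|\psi_r*\sigma|\,dx .
\]
The first term contributes $\lesssim[f]^2$. To the second we apply Lemma \ref{lem:square} for almost every fixed $x$, with $d=1$ and $U=I_{s'}$. Assumption \ref{ass2} is trivially satisfied here, because $A(x,\cdot)$ does not depend on $t$. Integration in $x$ gives the bound $\Phi(s')+K_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:time}]
We have $[\eta f]^2\lesssim\delta^{-2}K_0$. So \eqref{t1}, \eqref{t2} and Young's inequality give
\[
\Phi(s)\le\tfrac12\Phi(s')+C(s'-s)^{-2}K_0\qquad(0\le s<s'\le\tau/2).
\]
As $\Phi$ is bounded, the iteration lemma \cite[Lemma 6.1]{Giu} yields $\Phi(\tau/4)\lesssim K_0$. Now apply \eqref{t2} with $s=0$ and $s'=\tau/4$.
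\end{proof}

\section{Estimates in space direction}

\subsection{Second derivatives up to the boundary}\label{ssec:bdry}
In this subsection $\Omega$ is a bounded smooth domain with outer normal $\nu$. We assume that $F$ has \emph{quadratic growth}, meaning that $a$ is bounded above and below by positive constants. These bounds do not enter the estimates, and the assumption is removed in the appendix. We now have $W=H\cap W^{1,2}_0(\Omega)$.

Fix a smooth function $\rho$ with $\rho=0$ and $\nabla\rho=\nu$ on $\dO$. Consider the vector fields
\[
X_{kj}=\partial_k\rho\,e_j-\partial_j\rho\,e_k .
\]
They are solenoidal, and near $\dO$ they span the tangent spaces of the level sets of $\rho$. We write $Xg=(X\cdot\nabla)g$ and $\nabla_{\tan}g=(X_{kj}g)_{k,j}$.

We need two trace inequalities for $g\in W^{1,2}(\Omega)$. The first is
\begin{equation}\label{tr1}
\|g\|^2_{W^{1/2,2}(\dO)}\lesssim\|g\|_{W^{1,2}}\big(\|g\|_2+\|\nabla_{\tan}g\|_2\big).
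\end{equation}
To see this, localize and use $-\rho$ as the last coordinate. The partial Fourier transform then satisfies $|\xi'||\hat g(\xi',0)|^2\le2\int_0^\infty|\xi'||\hat g||\partial_n\hat g|\,dx_n$, and one integrates in $\xi'$. The second is
\begin{equation}\label{tr2}
\int_{\dO}\!\int_\Omega\frac{|g(x)-g(y)|^2}{|x-y|^{n+1}}\,dx\,dS_y+\int_{\dO}\!\int_{\dO}\frac{|g(x)-g(y)|^2}{|x-y|^n}\,dS_x\,dS_y\lesssim\|\nabla g\|_2^2 .
\end{equation}
The second integral, and the part of the first where $x$ is away from $\dO$, are bounded by the trace theorem and Poincar\'e's inequality. For $x$ near $\dO$, let $\bar x$ be the nearest boundary point and $d=|x-\bar x|$. Then $|x-y|\gtrsim d+|\bar x-y|$. Insert $g(\bar x)$, and integrate the two resulting terms in $y$ and in $d$, respectively. One obtains $\int|g(x)-g(\bar x)|^2d^{-2}\,dx$, which Hardy's inequality controls, and the second integral again.

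We are going to test the equation with $\Pi\Delta u$. The next lemma collects all boundary contributions, including that of the pressure, in one bilinear form.

\begin{lemma}\label{lem:form}
There is a bilinear form $\Lambda$ on $W^{1,2}(\Omega;\M)$ with the following properties.
\begin{enumerate}
\item For $\sigma\in W^{1,2}(\Omega;\M)$ and $v\in W\cap W^{2,2}(\Omega)$,
\[
\int_\Omega\Div\sigma\cdot\Pi\Delta v=\int_\Omega\nabla\sigma:\nabla Dv+\Lambda(\sigma,Dv).
\]
\item $|\Lambda(\sigma,q)|\lesssim\|\sigma\|_{W^{1,2}(\Omega)}\|q\|_{W^{1/2,2}(\dO)}$.
\item If $\sigma$ and $q$ are Lipschitz and have disjoint supports in $\overline\Omega$, then
\[
|\Lambda(\sigma,q)|\lesssim\int_{\dO}\!\int_\Omega\frac{|\sigma(x)||q(y)|}{|x-y|^{n+1}}\,dx\,dS_y+\int_{\dO}\!\int_{\dO}\frac{|\sigma(x)||q(y)|}{|x-y|^n}\,dS_x\,dS_y .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
On $\dO$ we have $\nabla v=\partial_\nu v\otimes\nu$ and $\partial_\nu v=\ell(Dv)$. Here $\ell(q)=q\nu$ if $D=\nabla$, and $\ell(q)=2q\nu-(q\nu\cdot\nu)\nu$ if $D=\eps$. For smooth $\sigma$ and $v$, the divergence theorem gives
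\[
\int_\Omega\Div\sigma\cdot\Delta v-\int_\Omega\nabla\sigma:\nabla Dv=\sum_{i,j,k}\int_{\dO}X_{kj}\sigma_{ij}\,\partial_kv_i\,dS .
\]
By density this extends to $\sigma\in W^{1,2}$ and $v\in W^{2,2}$, with the duality of $W^{-1/2,2}(\dO)$ and $W^{1/2,2}(\dO)$ on the right. We therefore define
\[
\Lambda_1(\sigma,q)=\sum_{i,j,k}\big\langle X_{kj}\sigma_{ij},\ell_i(q)\nu_k\big\rangle_{\dO}.
\]
This form satisfies (b) and vanishes for disjoint supports. For \eqref{sys} we take $\Lambda=\Lambda_1$.

For \eqref{stokes} write $\Pi\Delta v=\Delta v-\nabla h$. Since $\Delta v=\Div(\nabla v-(\nabla v)^T)$, every smooth function $\xi$ satisfies
\begin{equation}\label{neumann}
\int_\Omega\nabla h\cdot\nabla\xi\,dx=\int_{\dO}b(q)\cdot\nabla\xi\,dS,
\end{equation}
where $q=\eps v$ and $b(q)$ is the tangential part of $\ell(q)$. For arbitrary $q\in W^{1,2}(\Omega;\M)$, the right-hand side of \eqref{neumann} is $\lesssim\|q\|_{W^{1/2,2}(\dO)}\|\nabla\xi\|_2$, because $b(q)$ is tangential. So \eqref{neumann} defines $\nabla h[q]\in L^2$, and
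\[
\Lambda(\sigma,q):=\Lambda_1(\sigma,q)-\int_\Omega\Div\sigma\cdot\nabla h[q]\,dx
\]
satisfies (a) and (b).

The Neumann function $\Gamma$ of the Laplacian on $\Omega$ obeys the classical bounds \cite{Sol}
\[
|\nabla_x^m\nabla_y\Gamma(x,y)|\lesssim|x-y|^{1-n-m}\qquad(x,y\in\overline\Omega,\ m=1,2).
\]
Away from the support of $q$, the function $h=h[q]$ is smooth up to the boundary, and
\[
\nabla h(x)=\int_{\dO}\nabla_x\nabla_y\Gamma(x,y)\,b(q)(y)\,dS_y .
\]
For disjoint supports we may thus integrate by parts:
\[
\int_\Omega\Div\sigma\cdot\nabla h=\int_{\dO}\sigma\nu\cdot\nabla h-\int_\Omega\sigma:\nabla^2h .
\]
The bounds for $\Gamma$ now give (c).
\end{proof}

The decisive point is that $\Lambda$ is controlled by tangential derivatives, up to a small error.

\begin{lemma}\label{lem:bdry}
Let $q\in W^{1,2}(\Omega;\M)$. Put $G=|V(q)|+|\nabla V(q)|$ and $G_{\tan}=|V(q)|+|\nabla_{\tan}V(q)|$. For every $\gamma>0$,
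\[
|\Lambda(A(\cdot,q),q)|\le\gamma\|G\|_2^2+C(\gamma,\kappa,\Omega,N)\|G_{\tan}\|_2^2 .
\]
\end{lemma}

\begin{proof}
By quadratic growth, $A$ and $V$ are Lipschitz in $Q$. Also $V$ is $C^1$ away from $0$, and $\nabla q=0$ almost everywhere on $\{q=0\}$. Hence convergence of $q$ in $W^{1,2}$ implies strong convergence of $V(q)$ and weak convergence of $A(\cdot,q)$ in $W^{1,2}$. By Lemma \ref{lem:form}(b), we may therefore assume that $q\in C^\infty(\overline\Omega)$.

We use the decomposition of Subsection \ref{ssec:pre} with $U=\Omega$. The series $\sum q_k$ and $\sum\sigma_j$ converge in $W^{1,2}$, so it suffices to bound $\sum_{j,k}|\Lambda(\sigma_j,q_k)|$. Fix $M\ge3$.

Let $|j-k|<M$. The chain rule gives $|q_k|+|\nabla_{\tan}q_k|\lesssim a_k^{-1/2}G_{\tan}1_{E_k}$. By Lemma \ref{lem:form}(b), \eqref{tr1} and Lemma \ref{lem:dyadic}(a),
\[
|\Lambda(\sigma_j,q_k)|\lesssim(a_j/a_k)^{1/2}\,g_j\,g_k^{1/2}\,\|G_{\tan}\|^{1/2}_{L^2(E_k)} .
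\]
By \eqref{index} and H\"older's inequality, these terms add up to at most $C_M\|G\|_2^{3/2}\|G_{\tan}\|_2^{1/2}$.

Let $|j-k|\ge M$ and $l=\max\{j,k\}$. Then $\sigma_j$ and $q_k$ have disjoint supports. By Lemma \ref{lem:dyadic}(b),
\[
|\sigma_j(x)||q_k(y)|\lesssim2^{-|j-k|/\kappa}\phi(2^l)\,|\chi_l(x)-\chi_l(y)|^2 .
\]
Lemma \ref{lem:form}(c), \eqref{tr2} and Lemma \ref{lem:dyadic}(a) give $|\Lambda(\sigma_j,q_k)|\lesssim2^{-|j-k|/\kappa}g_l^2$. These terms add up to at most $C2^{-M/\kappa}\|G\|_2^2$, with $C$ independent of $M$. Choose $M$ large and apply Young's inequality.
\end{proof}

\begin{proposition}\label{pro:quad}
For quadratic growth and $f\in L^2(0,T;H\cap W^{1,2})$, the first estimate of Theorem \ref{thm:second} holds. For $f\in H\cap W^{1,2}$ the second holds. The constants depend only on the quantities listed there.
\end{proposition}

\begin{proof}
By \eqref{en2} and Lemma \ref{lem:H2} below, $w\in L^2(0,T;H)$ and $u\in L^2(0,T;W^{2,2})$. Hence
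\begin{equation}\label{strong}
w-\Pi\Div\sigma=f .
\end{equation}
Put $R=\int_\Omega\phi(|q|)+\phi^*(|f|)+\phi^*(|\nabla f|)\,dx$. For any bounded vector field $X$, the assumptions give
\begin{equation}\label{coerc}
X\sigma:Xq\ge c|XV|^2-C|V|^2 .
\end{equation}

\emph{Step 1: all directions.} Multiply \eqref{strong} by $-\Delta u$. By Lemma \ref{lem:form}(a),
\[
\frac12\frac d{dt}\|\nabla u\|_2^2+\int_\Omega\nabla\sigma:\nabla q=-\Lambda(\sigma,q)+\int_\Omega\nabla f:\nabla u-\int_{\dO}f\cdot\partial_\nu u .
\]
On $\dO$ we have $|\partial_\nu u|\lesssim|q|$. The inequalities of Young and Korn and the trace inequality for $W^{1,1}$ bound the last two terms by
\[
CR+C\int_{\dO}\phi^*(|f|)+|V|^2\lesssim R+\|V\|_2\|\nabla V\|_2 .
\]
With \eqref{coerc} and Lemma \ref{lem:bdry} we arrive at
\begin{equation}\label{normal}
\frac d{dt}\|\nabla u\|_2^2+c\|\nabla V\|_2^2\le C\|\nabla_{\tan}V\|_2^2+CR .
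\end{equation}

\emph{Step 2: tangential directions.} Let $X$ be one of the $X_{kj}$. Put $\cL v=Xv$ for \eqref{sys}, and $\cL v=Xv-(\nabla X)v$ for \eqref{stokes}. The operator $\cL$ maps test functions to test functions, so it maps $W$ into $H$. Its formal adjoint is $-\cL$ plus a bounded multiplication operator. Since $X$ is tangential, $y:=\cL u$ belongs to $W$.

Multiply \eqref{strong} by $-\cL y\in H$. The terms with $w$ and $f$ are
\[
-\int_\Omega w\cdot\cL y=\frac12\frac d{dt}\|y\|_2^2+O(\|w\|_2\|\nabla u\|_2),\qquad\int_\Omega f\cdot\cL y=O(R).
\]
For a test function $y$ we have $D\cL y=XDy+O(|y|+|\nabla y|)$. Two integrations by parts give
\[
\int_\Omega\Div\sigma\cdot\cL y=\int_\Omega X\sigma:Dy+O\Big(\int_\Omega|\sigma|(|y|+|\nabla y|)\Big),
\]
and by density this holds for all $y\in W$. Next, $Dy=Xq+Z$, where $Z$ is linear in $(u,\nabla u)$ with smooth coefficients. Since $\int X\sigma:Z=-\int\sigma:XZ$, we obtain
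\[
\int_\Omega\Div\sigma\cdot\cL y=\int_\Omega X\sigma:Xq+O\Big(\int_\Omega|\sigma|(|u|+|\nabla u|+|\nabla^2u|)\Big).
\]
By \eqref{second}, $|\sigma||\nabla^2u|\lesssim a(|q|)|q||\nabla q|\lesssim|V||\nabla V|$. The other two error terms are $O(R)$ by the inequalities of Young, Poincar\'e and Korn. With \eqref{coerc} we find
\begin{equation}\label{tang}
\frac d{dt}\|\cL u\|_2^2+c\|XV\|_2^2\le C\big(R+\|V\|_2\|\nabla V\|_2+\|w\|_2\|\nabla u\|_2\big).
\end{equation}

\emph{Step 3.} Sum \eqref{tang} over all $X$, multiply by a large constant $\lambda$, and add \eqref{normal}. Put $Y=\|\nabla u\|_2^2+\lambda\sum_X\|\cL u\|_2^2$, so that $Y\sim\|\nabla u\|_2^2$. After Young's inequality,
\[
Y'+c\|\nabla V\|_2^2\le C\big(R+\|w\|_2Y^{1/2}\big).
\]
By \eqref{en2}, $\int_0^TR+\|w\|_2^2\,dt\lesssim K$. Gronwall's lemma gives the first estimate.

In the steady case the same computation has $w=0$ and $Y'=0$, so $\|\nabla V\|_2^2\lesssim R$. Testing with the solution itself gives $\int\phi(|q|)\lesssim\int\phi^*(|f|)$. This proves the second estimate.
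\end{proof}

The appendix deduces Theorem \ref{thm:second} from this proposition.

\subsection{The half derivative in space}

\begin{proof}[Proof of Theorem \ref{thm:space}]
Reflect $f$ at $t=T$ and continue $u$ to $(0,2T)$. Put $K_1=K+\|f_t\|^2_{L^2(Q_T)}$, $I=(\tau/4,7T/4)$ and $U=I\times\Omega$. By Theorems \ref{thm:time} and \ref{thm:second} and \eqref{en2},
\begin{equation}\label{known}
\|w\|^2_{W^{1/2,2}(I;L^2(\Omega))}+\|V\|^2_{W^{1,2}(U)}+\|\nabla u\|^2_{L^2(U)}\lesssim K_1 .
\end{equation}
It remains to estimate $w$ in $L^2(\tau,T;W^{1/2,2}(\Omega))$.

Fix $\eta\in C_c^\infty((\tau/2,3T/2))$ with $\eta=1$ on $(\tau,T)$, and let $r_1=\min\{1,\tau/4\}$. For a function $g$ of $(r,t,x)$ write
\[
\langle g\rangle=\int_0^{r_1}\!\!\int_I\int_{\Omega_r}\eta^2g\,r^2\,dx\,dt\,dr .
\]
We apply Lemma \ref{lem:besov} to $w(t)$. The range $r>r_1$ is controlled by $\|w\|_2^2$. So it suffices to show that $\langle|\theta_r*\nabla\cC w|^2\rangle\lesssim K_1$ for each $\theta\in C_c^\infty(B_1)$.

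Choose $\vartheta\in C_c^\infty(\R)$ with integral $1$ and with support so small that $\Theta(t,x)=\vartheta(t)\theta(x)$ is supported in the unit ball of $\R^{1+n}$. Put $Z=\Theta_r*\nabla\cC w$, with convolution in time and space. By \eqref{known},
\[
\langle|\theta_r*\nabla\cC w-Z|^2\rangle\lesssim\int_0^{r_1}\!\!\int_I\eta^2\|w-\vartheta_r*w\|_2^2\,dt\,\frac{dr}{r^2}\lesssim K_1 .
\]

We now express $Z$ in two ways. By \eqref{second}, $\nabla\cC w$ is a combination of the derivatives $\partial_t\partial_jq$. On the other hand $\cC w=\cC(\Div\sigma+f)$ in the sense of distributions, since $\cC$ annihilates the pressure gradient in \eqref{stokes}. Therefore
\[
Z=r^{-2}\psi_r*q\qquad\text{and}\qquad Z=r^{-3}\tilde\psi_r*\sigma+Z_f,\quad Z_f:=\Theta_r*\nabla\cC f .
\]
The entries of the tensor-valued kernels $\psi$ and $\tilde\psi$ are combinations of second and third derivatives of $\Theta$, respectively. So their moments of order $0$ and $1$ vanish. Multiply the two expressions, and apply Lemma \ref{lem:square} with $d=n+1$. With \eqref{known} this gives
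\[
\langle|Z|^2\rangle\le CK_1+\langle Z\cdot Z_f\rangle .
\]

Finally, $Z=r^{-1}\partial_t(\psi^1_r*\nabla u)$ and $Z_f=r^{-2}\psi^2_r*f$, with kernels $\psi^1,\psi^2$ of mean zero. We integrate by parts in $t$ for each fixed $r$. The Cauchy--Schwarz inequality and \eqref{planch} then give
\[
|\langle Z\cdot Z_f\rangle|\lesssim\|\nabla u\|_{L^2(U)}\big(\|f\|_{L^2(U)}+\|f_t\|_{L^2(U)}\big)\lesssim K_1 .\qedhere
\]
\end{proof}

\subsection{Rough data}

\begin{proof}[Proof of Theorem \ref{thm:rough}]
For $0<h\le\tau/2$ put $w^h(t)=(u(t)-u(t-h))/h$. All norms are taken over $(\tau,T)\times\R^n$, and constants may depend on the data.

Theorem \ref{thm:time}, with $\tau/2$ in place of $\tau$, gives $\|w-w^h\|_2\le Ch^{1/2}$. For $p\ge2$, \eqref{mono} implies $|Q-P|^p\lesssim|V(Q)-V(P)|^2$. The inequalities of Korn and H\"older and the bound for $\partial_tV$ then give
\[
\|\nabla w^h\|_2\le C\|Dw^h\|_p\le Ch^{2/p-1}.
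\]
Hence $\|w(\cdot,\cdot+y)-w\|_2\le C(h^{1/2}+|y|h^{2/p-1})$. Choose $h=\frac\tau2|y|^{2\beta_p}$.
\end{proof}

\section{Optimality}

In this section $A_0(s)=|s|^{p-2}s$.

\begin{proof}[Proof of Theorem \ref{thm:opt}(a)]
We perturb a separable solution and adjust the integrand to fit. Let $\psi$ solve $(A_0(\psi'))'+\psi=0$ with $\psi(0)=0$ and $\psi'(0)=1$. The quantity $\frac{p-1}p|\psi'|^p+\frac12\psi^2$ is constant and $\psi$ is periodic. Let $L$ be its first positive zero and $\Omega=(0,L)$. Let $\gamma'=-\gamma^{p-1}$ with $\gamma(0)=1$, and take $T$ such that $\gamma>0$ on $[0,T]$. Then $v=\gamma(t)\psi(x)$ solves \eqref{plap} with $f=0$.

Choose a compact interval $I\subset\Omega$ on which $\psi'>0$. On $S=[0,T]\times I$ the function $v$ is smooth, with $v_x>0$ and $v_{xt}<0$. Let $\zeta$ be smooth, compactly supported in the interior of $S$, and equal to $1$ on an open rectangle $S'$. Choose $\tau$ so small that $\zeta=0$ for $t\le2\tau$. For small $\lambda>0$ put
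\[
\Theta=\lambda\,\zeta\sum_{k\ge1}k^{-2}16^{-k}\sin(4^kt)\sin(2^kx),\qquad u=v+\Theta_x .
\]
The functions $\Theta_t$ and $\Theta_{xx}$ are of class $C^1$, with norm $O(\lambda)$. Hence $(t,x)\mapsto(x,u_x(t,x))$ is a $C^1$-diffeomorphism of $S$ onto its image, uniformly for small $\lambda$. On this image define $B$ by
\[
B(x,u_x)=A_0(v_x)-A_0(u_x)+\Theta_t ,
\]
and extend it by zero. Then $B$ is of class $C^1$ with norm $O(\lambda)$, and it is supported in a fixed compact subset of $\Omega\times(0,\infty)$.

For small $\lambda$, the function $A=A_0+B$ and its primitive $F$ satisfy Assumptions \ref{ass1} and \ref{ass2} with $p$-growth. Moreover,
\[
(A(x,u_x))_x=(A_0(v_x)+\Theta_t)_x=v_t+\Theta_{xt}=u_t ,
\]
so $u$ solves \eqref{sys} with $f=0$ and $u_0=\psi$.

On $S'$ we have $u_t=v_t+\lambda\sum_kk^{-2}2^{-k}\cos(4^kt)\cos(2^kx)$. Fix $\xi\in C_c^\infty(S')$ with integral $1$. Integration by parts in the oscillating terms shows that
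\[
c_k:=\iint\xi\,u_t\cos(4^kt)\cos(2^kx)\,dx\,dt=\tfrac\lambda4k^{-2}2^{-k}+O(4^{-k}).
\]
If $u_t\in\cN^{\alpha,2}(\tau,T;L^2)$ with $\alpha<1$, then a shift of $t$ by $\pi4^{-k}$ gives $|c_k|\le C4^{-\alpha k}$. This forces $\alpha\le\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:opt}(b)]
The Barenblatt solution \cite{DiB} is
\[
\mathcal B(t,x)=t^{-n/m}\Big(1-c\,\big(|x|t^{-1/m}\big)^{\frac p{p-1}}\Big)_+^{\frac{p-1}{p-2}},\qquad m=n(p-2)+p,
\]
with a suitable $c=c(n,p)>0$. Take $u(t)=\mathcal B(1+t)$ on $\R^n$ or on a large ball. Outside the support $u_t=0$. At a small distance $d$ inside the free boundary, $u_t\sim d^{1/(p-2)}$. Therefore $\|u_t(t,\cdot+he_1)-u_t(t)\|_2^2\ge c'h^{1+2/(p-2)}$ for small $h$, uniformly in $t\in(0,T)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:opt}(c)]
Let $\Omega=(0,1)$, and let $\psi$ be the $1$-periodic extension of a nonzero function in $C_c^\infty((0,\frac12))$. Put $r_k=2^{-k}$ and $h_k=r_k^{2\beta_p}$. For large $k$ choose disjoint intervals $I_k=(x_k,x_k+\ell_k)\subset\Omega$, where $\ell_k\sim k^{-2}$ is an integer multiple of $r_k$. Define
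\[
u(t,x)=h_k^{3/2}\sin(t/h_k)\,\psi\big((x-x_k)/r_k\big)\quad\text{for }x\in I_k,
\]
and $u=0$ elsewhere. Then $u_x$ is bounded and $u(0)=0$.

We have $h_k^{3(p-1)/2}r_k^{-p}=h_k^{1/2}$. So on $I_k$ the function $f:=u_t-(A_0(u_x))_x$ equals $h_k^{1/2}\Psi(t/h_k,(x-x_k)/r_k)$, where
\[
\Psi(t,x)=\psi(x)\cos t-A_0(\sin t)\,(A_0(\psi'))'(x).
\]
The function $\Psi$ is bounded and Lipschitz in $t$. Thus the squared seminorm of $f$ in $W^{1/2,2}(0,T;L^2)$ is at most
\[
C\sum_k\ell_k\int_0^\infty\min\{h_k,s^2/h_k\}\,\frac{ds}{s^2}=2C\sum_k\ell_k<\infty .
\]
For $y=r_k/2$ and large $k$, the integral in \eqref{rough} is at least $c\,\ell_kh_k\sim k^{-2}|y|^{2\beta_p}$. This excludes every exponent larger than $\beta_p$.
\end{proof}

\begin{remark}\label{rem:u0}
The hypothesis $\nabla u_0\in L^2$ is not listed in \cite[Theorem 2.4]{FS}, but some such condition is necessary on $\R^n$. Let $p>2$, $f=0$ and $r_k=2^{-k}$. The functions $r_k^{p/(p-2)}\mathcal B(1+t,x/r_k)$ solve \eqref{plap}. For each large $k$, add up about $k^{-2}r_k^{-n-2p/(p-2)}$ translates of the $k$-th function, all far apart from each other. The sum is a solution with $u_0\in L^2$ and $\nabla u_0\in L^p$. For $y=r_ke_1$ the integral in \eqref{rough} is at least $ck^{-2}$. So $u_t$ has no positive order of spatial differentiability in $L^2$.
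\end{remark}

\section{Appendix}

The following fact is classical, compare \cite{FuS,MNR}. We recall the argument, since $A$ depends on $x$.

\begin{lemma}\label{lem:H2}
In the setting of Subsection \ref{ssec:bdry}, let $g\in L^2(\Omega)$. Let $v\in W$ satisfy $\int A(x,Dv):D\xi=\int g\cdot\xi$ for all $\xi\in W$. Then $\|v\|_{W^{2,2}}\le C\|g\|_2$, where $C$ may depend on the bounds for $a$.
\end{lemma}

\begin{proof}
Let $X$ be a smooth vector field tangent to $\dO$, solenoidal in the case of \eqref{stokes}, and let $\Phi_s$ be its flow. Put $T_sv=v\circ\Phi_s$ for \eqref{sys}, and $T_sv=(\nabla\Phi_s)^{-1}v\circ\Phi_s$ for \eqref{stokes}. Then $T_s$ preserves $W$, and
\[
\|DT_sv-(Dv)\circ\Phi_s\|_2\le C|s|\,\|v\|_{W^{1,2}} .
\]
Test the equation with $T_{-s}\xi$ and change variables. This shows that $T_sv$ solves the same equation up to an error bounded by $C|s|\,\|g\|_2\|\xi\|_{W^{1,2}}$. Strong monotonicity gives $\|T_sv-v\|_{W^{1,2}}\le C|s|\,\|g\|_2$, and so $X\nabla v\in L^2$.

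For \eqref{stokes} it follows that $\nabla(X\pi)\in W^{-1,2}$, so $X\pi\in L^2$ by the inequality of Ne\v cas. Fields with compact support give interior regularity, and hence the equation holds almost everywhere.

Near $\dO$ only $z=\partial_\nu^2v$ remains, where $\nu=\nabla\rho/|\nabla\rho|$. For \eqref{stokes}, its normal component is controlled through $\Div v=0$. Multiply the equation by $z$ or, for \eqref{stokes}, by its tangential part. Ellipticity gives
\[
|z|\le C\big(|g|+|\nabla v|+|\nabla_{\tan}\nabla v|+|\nabla_{\tan}\pi|\big),
\]
where the last term is absent for \eqref{sys}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:second}]
\emph{The whole space.} Let $\Delta_h$ be a spatial difference with step $h$. By Assumption \ref{ass2} and \eqref{mono},
\[
\Delta_h\sigma:\Delta_hq\ge c|\Delta_hV|^2-C|h|^2\big(|V|^2+|V(\cdot+h)|^2\big).
\]
Test \eqref{weak} with $\Delta_{-h}\Delta_hu$ and use the inequalities of Young and Korn. This gives
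\[
\frac d{dt}\|\Delta_hu\|_2^2+c\|\Delta_hV\|_2^2\le C|h|^2\int\phi(|q|)+\phi^*(|\nabla f|)\,dx .
\]
Integrate in time, use \eqref{en2} and let $h\to0$.

\emph{Bounded domains: reduction to smooth forces.} By \eqref{stab}, its steady analogue and lower semicontinuity, we may assume that $f$ is smooth up to the boundary. We may also replace $f$ by the smooth function $\Pi f$, because
\[
\int_\Omega\phi^*(|\Pi f|)+\phi^*(|\nabla\Pi f|)\lesssim\int_\Omega\phi^*(|f|)+\phi^*(|\nabla f|).
\]
Indeed, $\Pi$ is bounded on $W^{1,r}(\Omega)$ for $1<r<\infty$. The map $f\mapsto(f,\nabla f)$ has a left inverse $L^r\to W^{1,r}$ that is independent of $r$, given by the Neumann problem for $1-\Delta$. So $(f,\nabla f)\mapsto(\Pi f,\nabla\Pi f)$ extends to an operator bounded on every $L^r$. Marcinkiewicz interpolation gives the displayed estimate.

\emph{Approximation of the integrand.} For $0<\delta<1$ put
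\[
F_\delta(x,Q)=\min_{P\in\M}\Big\{F(x,P)+\frac{|Q-P|^2}{2\delta}\Big\}+\frac\delta2|Q|^2 .
\]
Define $\phi_\delta$ from $\phi$ in the same way, and let $A_\delta,a_\delta,V_\delta$ be the associated functions. The minimizer $P$ satisfies $Q=P+\delta A(x,P)$, and $A_\delta(x,Q)=A(x,P)+\delta Q$. Let $s$ solve $|Q|=s+\delta\phi'(s)$. Since $|Q|\sim|P|+\delta\phi'(|P|)$, \eqref{index} gives $s\sim|P|$. For $Q\ne0$,
\begin{gather*}
D_QA_\delta(x,Q)=\big(D_QA(x,P)^{-1}+\delta\big)^{-1}+\delta,\\
a_\delta(|Q|)=\big(a(s)^{-1}+\delta\big)^{-1}+\delta,\qquad\phi_\delta''(|Q|)=\big(\phi''(s)^{-1}+\delta\big)^{-1}+\delta .
\end{gather*}
Moreover, $Q\mapsto A_\delta(y,Q)-\delta Q$ is $\delta^{-1}$-Lipschitz and takes the value $A(y,P)$ at $P+\delta A(y,P)$. Therefore
\[
|A_\delta(x,Q)-A_\delta(y,Q)|\le2|A(x,P)-A(y,P)|\lesssim\phi_\delta'(|Q|)|x-y| .
\]
So $F_\delta$ has quadratic growth and satisfies Assumptions \ref{ass1} and \ref{ass2} with a constant that depends only on $\kappa$. In addition, $\phi_\delta(s)\le\phi(s)+\frac\delta2s^2$ and $\phi_\delta^*(s)\le\phi^*(s)+\frac\delta2s^2$. As $\delta\to0$, we have $A_\delta\to A$ and $V_\delta\to V$ locally uniformly in $Q$.

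\emph{Passage to the limit.} Let $u_\delta$ be the solution for $F_\delta$. Proposition \ref{pro:quad} gives the desired estimate for $u_\delta$, with right-hand side $CK+o(1)$. By \eqref{en2} and Theorem \ref{thm:time}, $u_\delta$ is bounded in $W^{1,2}(0,T;H)$, and $V_\delta(Du_\delta)$ is bounded in $W^{1,2}((\tau,T)\times\Omega)$ for every $\tau>0$.

Along a subsequence, $u_\delta$ converges weakly to some $\bar u$. By compactness, $V_\delta(Du_\delta)$ converges almost everywhere, and hence so does $Du_\delta$. By \eqref{index} and \eqref{en2}, both $Du_\delta$ and $A_\delta(\cdot,Du_\delta)$ are bounded in $L^r(Q_T)$ for some $r>1$. They therefore converge in $L^1$, to $D\bar u$ and $A(\cdot,D\bar u)$.

By Fatou's lemma, $\phi(|D\bar u|)$ is integrable. On a smooth domain $W=\{v\in H\cap W^{1,1}_0:\nabla v\in L^\phi\}$, so $\bar u(t)\in W$ for almost every $t$. Thus $\bar u$ solves \eqref{weak} with initial value $u_0$, and $\bar u=u$ by uniqueness. The estimate passes to the limit by weak lower semicontinuity.

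The steady case is the same. There the compactness comes directly from the bound for $V_\delta(Dv_\delta)$ in $W^{1,2}(\Omega)$.
\end{proof}

\end{document}
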